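\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}
\newtheorem{cor}{Corollary}
\newtheorem{lem}{Lemma}
\newtheorem{defn}{Definition}
\theoremstyle{definition}
\newtheorem{rem}{Remark}

\newcommand{\Z}{{\bf Z}}
\newcommand{\Q}{{\bf Q}}
\newcommand{\R}{{\bf R}}
\newcommand{\C}{{\bf C}}
\newcommand{\A}{{\bf A}}
\newcommand{\cA}{\mathfrak A}
\newcommand{\cB}{\mathfrak B}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fc}{\mathfrak c}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fn}{\mathfrak n}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\newcommand{\pf}[1]{\medskip\noindent{\bf Proof of #1.}}

\begin{document}

\title[Picard modular groups without embedded eigenvalues]
{Twists of the Picard modular groups without embedded eigenvalues}
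\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every Picard modular group, over any imaginary quadratic field and in any
complex dimension $n\geq 2$, has a finite dimensional unitary representation for which
the automorphic Laplacian has continuous spectrum and no embedded eigenvalue. The
representations are induced from almost every member of a family of characters of a
principal congruence subgroup. As a consequence, every Picard modular variety has a tower
of finite covers, converging locally to the complex hyperbolic space, in which the embedded
eigenvalues of the untwisted Laplacian have density zero.
\end{abstract}
\maketitle

\section{Introduction}

This paper shows that a unitary twist can remove all the embedded eigenvalues of a Picard
modular group. Let $E$ be an imaginary quadratic field with ring of integers $\mathcal O$,
let $n\geq2$, and give $V=E^{n+1}$ the Hermitian form
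\begin{equation}
\langle x,y\rangle=x_0\bar y_n+x_n\bar y_0+\sum_{l=1}^{n-1}a_lx_l\bar y_l,
\label{form}
\end{equation}
where the $a_l$ are positive integers. The Picard modular group consists of the isometries
of $V$ with entries in $\mathcal O$, and $\Gamma(R)$ denotes its principal congruence
subgroup of level $R$. Every nonuniform arithmetic lattice in $PU(n,1)$ is commensurable
with such a group. We normalize the curvature of the complex hyperbolic space ${\bf CH}^n$
to lie in $[-4,-1]$. The continuous spectrum of the automorphic Laplacian is then
$[n^2,\infty)$, and an $L^2$ eigenvalue in this interval is called {\it embedded}.

The existence of embedded eigenvalues is one of the problems that led Francsics and Lax
\cite{FL} to their fundamental domain for $E=\Q(i)$, $n=2$. They observed that a symmetry
of the domain produces infinitely many. Congruence subgroups have many embedded eigenvalues
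for arithmetic reasons \cite{Re}, \cite{LM}. Whether there are many for a general lattice
with a general unitary representation is a question that goes back to Selberg \cite{S1}.
For hyperbolic surfaces, Phillips and Sarnak predicted that they disappear when the surface
\cite{PS1} or the character \cite{PS2} is deformed. The results in this direction of
Phillips--Sarnak, Wolpert \cite{W} and Luo \cite{Lu} assume bounds on multiplicities.
Unconditional absence of embedded eigenvalues was proved by Colin de Verdi\`ere \cite{CV}
for generic metrics of variable curvature, and by Hillairet and Judge \cite{HJ} for the
Neumann problem on generic hyperbolic triangles with a cusp. These results are two
dimensional. Complex hyperbolic lattices are rigid, and we know of no earlier result of
this kind for them.

We deform the character so as to close some of the cusps, as in Selberg \cite{S2} and
Phillips--Sarnak \cite{PS2}. The deformation comes from Shimura's theta one-forms
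\cite{Sh}. The cusps are modelled on the Heisenberg group, and the deformation gives
information only on those Fourier coefficients that are trivial on its center. These do
not determine a cusp form in general. We overcome this by the choice of the initial
character, and by restricting to Picard modular surfaces, where Rogawski's classification
\cite{Ro} applies.

Our results are as follows.

\begin{thm}
Let $\Gamma_0\subset PU(n,1)$, $n\geq2$, be the image of a congruence subgroup of a Picard
modular group. Then $\Gamma_0$ has a finite dimensional unitary representation for which
the automorphic Laplacian has continuous spectrum $[n^2,\infty)$ and no embedded
eigenvalue.
\label{t1}
\end{thm}

In particular there are only finitely many cusp forms, so Weyl's law for cusp forms fails.
Theorem \ref{t2} says which twists have this property. Fix a purely imaginary
$\delta\in\mathcal O\setminus\{0\}$ and put
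\begin{equation}
\Xi=4\,{\rm diag}(1,\delta,2\delta,\dots,(n-1)\delta,-1),\qquad
\chi_R(\gamma)=e^{2\pi i\re\tr(\Xi(\gamma-1))/R^2}.
\label{chi}
\end{equation}
Then $\chi_R$ is a character of $\Gamma(R)/\Gamma(R^2)$.

\begin{thm}
There are an integer $M_1$ and a nonzero rational subspace
$W\subset\Hom(\Gamma(M_1),\R)$ with the following property. Let $M$ be a multiple of
$M_1$, let $b\geq1$, and let $R=M^k$ with $k$ large enough in terms of $M$ and $b$. Let
$j$ be an integer that is not divisible by $q^b$ for any prime $q\mid M$. Then for almost
every $\theta\in W$ the Laplacian for $\Gamma(R)$ with the character $\chi_R^{\,j}e^{i\theta}$
has continuous spectrum $[n^2,\infty)$ and no embedded eigenvalue.
\label{t2}
\end{thm}

The third theorem concerns the Laplacian without a twist. Let $\mathcal N(\Gamma,T)$ be the
number of its eigenvalues in $[n^2,T]$ on $\Gamma\backslash{\bf CH}^n$, with multiplicity.

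\begin{thm}
Every Picard modular group with $n\geq2$ has finite index subgroups
$\Gamma_1\supset\Gamma_2\supset\cdots$, with $\Gamma_i\subset\Gamma(M_1^i)$, such that
$$\lim_{i\to\infty}\frac{\mathcal N(\Gamma_i,T)}{\vol(\Gamma_i\backslash{\bf CH}^n)}=0
\quad\mbox{for every }T.$$
\label{t3}
\end{thm}

\begin{rem}
The manifolds in Theorem \ref{t3} converge to ${\bf CH}^n$ in the sense of Benjamini and
Schramm, since they cover a principal congruence tower. The limit multiplicity formula,
known for cocompact towers \cite{DW}, \cite{De}, would give the Plancherel measure of
$[n^2,T]$ as the limit. It therefore fails here.
\end{rem}

\begin{rem}
We make no claim about eigenvalues below $n^2$. Nor do we exhibit a lattice whose untwisted
Laplacian has no embedded eigenvalue; that problem remains open.
\end{rem}

\section{Preliminaries}

We fix notation for the groups and their cusps, and list the facts about $U(2,1)$ that will
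be used.

Let $G=U(V)$ and $G^1=SU(V)$, as groups over $\Q$, and let $e_0,\dots,e_n$ be the standard
basis. The stabilizers of the lines through $e_0$ and $e_n$ are the parabolic subgroups
$P=LN$ and $P^-=LN^-$. The group $N$ is a Heisenberg group with center $Z$. The dilation
$d(s)={\rm diag}(s,1,\dots,1,s^{-1})$ is central in $L$, and conjugation by it multiplies
$N/Z$ by $s$ and $Z$ by $s^2$. The involution $\iota\in G^1(\Z)$ exchanges $e_0$ and $e_n$
and changes the sign of $e_1$. The Lie algebra $\fg$ carries the nondegenerate form
$\tr(YY')$, and $\Xi\in\fg$. We write $\A$ for the adeles, $\A_f$ for the finite adeles,
and $\A^S$ for the adeles outside a finite set $S$ of primes. For a function $\varphi$ on
$G(\Q)\backslash G(\A)$ put
$$\varphi_Z(g)=\int_{Z(\Q)\backslash Z(\A)}\varphi(zg)\,dz.$$

Let $\Gamma=\Gamma(R)$, $R\geq3$. It is a neat subgroup of $G^1(\Q)$. A cusp $\fc$ is a
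$\Gamma$-class of isotropic lines in $V$. Its stabilizer $\Gamma_\fc$ is a lattice in a
conjugate $N_\fc$ of $N(\R)$, and $\fc$ has a neighborhood
$(\Gamma_\fc\backslash N_\fc)\times[1,\infty)$ with the metric
$$y^{-2}dy^2+y^{-2}g_1+y^{-4}g_2.$$
Here $g_1$ and $g_2$ are invariant metrics in the horizontal and central directions.

Let $\chi$ be a unitary character of $\Gamma$, and consider functions with
$f(\gamma z)=\chi(\gamma)f(z)$.

\begin{defn}
A cusp $\fc$ is open if $\chi$ is trivial on $\Gamma_\fc$. The abelian coefficients of $f$
at an open cusp are
$$f_{\fc,\xi}(y)=\int_{\Gamma_\fc\backslash N_\fc}f(x,y)e^{i\xi(x)}dx,\qquad
\xi\in\Lambda_\fc\equiv\Hom(\Gamma_\fc,2\pi\Z).$$
The constant term is $f_\fc=f_{\fc,0}$.
\end{defn}

A class $\theta\in\Hom(\Gamma,\R)$ restricts at $\fc$ to an element
$\theta_\fc\in\Hom(N_\fc,\R)$. We represent $\theta$, linearly, by a closed one-form that
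equals the invariant form $\theta_\fc$ on each cusp neighborhood. The operator
$\Delta_\theta$ of the quadratic form
$$Q_\theta(f)=\int_{\Gamma\backslash{\bf CH}^n}|df+i\theta f|^2$$
is unitarily equivalent to the Laplacian with character $\chi e^{i\theta}$. If
$\Delta_\theta f=\lambda f$, then at a cusp open for $\chi$
\begin{equation}
-y^2f_\fc''+(2n-1)yf_\fc'+|\theta_\fc|^2y^2f_\fc=\lambda f_\fc,\qquad\lambda=n^2-\nu^2.
\label{ode}
\end{equation}
If $\theta_\fc\neq0$, the square integrable solutions are the multiples of
$y^nK_\nu(|\theta_\fc|y)$. If $\theta_\fc=0$, the cusp contributes the continuous spectrum
$[n^2,\infty)$, and there is no nonzero square integrable solution for $\lambda\geq n^2$.

The horizontal Laplacian on $\Gamma_\fc\backslash N_\fc$ has compact resolvent, and its
kernel consists of parallel sections. Hence, on the neighborhood of $\fc$,
\begin{equation}
\int y^2|f|^2\leq C\int|df+i\theta f|^2
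\label{conf}
\end{equation}
in two cases: when $\chi e^{i\theta}$ is nontrivial on $\Gamma_\fc$; and when $\fc$ is
open, $\theta_\fc$ is small and $f_\fc=0$. The constant is locally uniform in $\theta$.
Note also that the pointwise norm of $\theta$ is $O(y)$.

Let $H\subset G$ be the unitary group of the span of $e_0,e_1,e_n$. It is quasi-split, with
Borel subgroup $B=P\cap H=TN_H$, and it contains $Z$. Let $I(\mu)$ be the principal series
normalized and induced from a character $\mu$ of $T$. We use three published results.

\smallskip
(F1) (\cite{BZ}, \cite{Ke}, \cite[\S12.2]{Ro}.) The representation $I(\mu)$ of $H(\Q_q)$ is
irreducible in each of the following cases: $q$ splits in $E$ and the three components of
$\mu$ have distinct restrictions to $\Z_q^\times$; $q$ does not split and $\mu(d(s))^2\neq1$
for some $s\in\Z_q^\times$; $q$ is inert, $\mu$ is unramified, and
$|\mu(t)|=|t_{00}|_E^\sigma$ with $|\sigma|<1/2$.

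(F2) (\cite[Ch.\ 12, 13]{Ro}.) The discrete spectrum of $H$ has multiplicity one. It is
partitioned into packets, and representations that agree at almost all places lie in the
same packet. A packet is called tempered if its base change to $GL_3(\A_E)$ is an isobaric
sum of unitary cuspidal representations. In the other packets no component at a nonsplit
prime is an irreducible principal series. The local packet at $v$ of a tempered packet has
one element if $v$ splits, or if it contains an irreducible principal series.

(F3) (\cite{GJR}; see also \cite{GRS}.) Every tempered packet contains a cuspidal
representation that is globally generic, that is, has a nonzero Whittaker coefficient.

\subsection{Outline of the proof}
Let $\chi=\chi_R^{\,j}$. In sections 3.1 and 3.2 we divide the open cusps into two sets
$\cA$ and $\cB$. Twisting by $W$ leaves $\cA$ open and closes $\cB$, and a wave entering
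through $\cB$ leaves entirely through $\cA$.

If embedded eigenvalues occur for a set of $\theta$ of positive measure, they come in
analytic families. In section 3.3 we follow such a family to a point where the cusps in
$\cB$ open. Equation (\ref{ode}) introduces the transcendental factor $|\theta|^{2\nu}$,
which forces the constant terms at $\cB$ to vanish. The points where these cusps open
include a lattice in $W$, and each lattice point removes another abelian coefficient. We
are left with a cusp form for $\chi$ whose abelian coefficients at $\cB$ vanish on
sublattices.

In section 3.4 we show that there is no such form. Invertible Hecke operators lead from
the sublattices to all abelian coefficients. The restrictions of the form to $H$ then have
vanishing Whittaker coefficients on a large set, while $\chi$ allows only globally generic
representations of $H$.

\section{Proof of the Main Theorems}

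\subsection{Construction of the space $W$}

Let $\mathcal H$ be the direct limit of $\Hom(\Gamma',\R)$ over the congruence subgroups
$\Gamma'\subset G^1(\Q)$. The group $G^1(\Q)$ acts on it by
$(\gamma\alpha)(x)=\alpha(\gamma^{-1}x\gamma)$. By strong approximation this extends to a
smooth action of $G^1(\A_f)$. Let $\rho:\mathcal H\to\Hom(N(\R),\R)$ be the restriction
map. It is invariant under $N(\Q)$, hence under $N(\A_f)$, and
$\rho(d(s)\alpha)=s^{-1}\rho(\alpha)$ for rational $s$. The restriction of $\alpha$ to the
cusp $\gamma^{-1}e_0$ is given by $\rho(\gamma\alpha)$.

\begin{lem}
There is $M_0\geq3$ such that $\Hom(\Gamma(M_0),\R)\to\Hom(N_\fc,\R)$ is onto for every
cusp $\fc$.
\label{ltheta}
\end{lem}

\pf{Lemma \ref{ltheta}} It is enough to show that $\rho\neq0$. Indeed, the image of $\rho$
is stable under $L\cap G^1(\Q)$, which acts irreducibly; $G^1(\Q)$ is transitive on
isotropic lines; and $G(\Z)$ has finitely many cusps and normalizes $\Gamma(M_0)$.

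We use gradients of theta functions, following Shimura \cite{Sh}. Rescale the coordinates
of $V_\R$ so that $a_l=1$. Points of ${\bf CH}^n$ are pairs $z=(w,z_n)$ with
$\im z_n>|w|^2/2$, and correspond to the negative vectors $\tilde z=(iz_n,w,1)$. Give
$V_\R$ the complex structure that is $i$ on $\tilde z^\perp$ and $-i$ on $\C\tilde z$.
Complex coordinates of $v=(v_0,v',v_n)$ are
$$\zeta_+=v_0-iz_nv_n,\qquad\zeta'=v'-v_nw,\qquad
\zeta_-=\langle\tilde z,v\rangle-w\cdot\zeta'.$$
With $c=1/|\delta|$, the symplectic form $c\im\langle\ ,\ \rangle$ is rational on $V$. It
has the complementary rational Lagrangians
$$\mathcal X=\{(v_0,v',0):v'\mbox{ real}\},\qquad
\mathcal Y=\{(0,ir,-m):r\mbox{ real},\ m\in\C\}.$$
On $\mathcal X$ we have $(\zeta_+,\zeta',\zeta_-)=(v_0,v',\bar v_0)$. So the pairing
$\im\langle v,\cdot\rangle$ of $v\in\mathcal Y$ with $\mathcal X$ extends to
$[v,\zeta]=r\cdot\zeta'+(\bar m\zeta_+-m\zeta_-)/2i$, and the period matrix is the
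quadratic form
$$\Omega_z(v)=[v,\zeta(v)]=z_n|m|^2+ir\cdot r+2m\,w\cdot r-\tfrac i2m^2\,w\cdot w.$$
Its imaginary part $(\im z_n-|w|^2/2)|m|^2+|r+\im(mw)|^2$ is positive definite. For a
Schwartz function $\phi$ on $\mathcal Y(\A_f)$ put
$$\vartheta_\phi(z,\zeta)=\sum_{v\in\mathcal Y(\Q)}\phi(v)e^{\pi ic\Omega_z(v)+2\pi ic[v,\zeta]}.$$
Differentiate at $\zeta=0$ along the component of $d\tilde z$ in $\tilde z^\perp$, whose
coordinates are $(i\,dz_n,dw,-w\cdot dw)$. Up to a constant we obtain
$$\alpha_\phi=\sum_v\phi(v)\bigl(\bar m\,dz_n+(2r-imw)\cdot dw\bigr)e^{\pi ic\Omega_z(v)}.$$

The metaplectic group splits over $G^1(\A)$, compatibly with the rational points \cite{GR},
\cite{Ku}. So $G^1(\A_f)$ acts smoothly on the functions $\phi$. Let $\gamma\in G^1(\Q)$
and $\gamma\tilde z=\kappa\,\widetilde{\gamma z}$. In the coordinates $\zeta$ the
determinant of $\gamma$ is $\kappa^{-2}$: one factor $\kappa^{-1}$ comes from
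$V_\R/\C\tilde z$ and one from $\langle\tilde z,v\rangle$. The theta transformation formula
therefore reads
$$\vartheta_{\gamma\phi}(\gamma z,\gamma\zeta)=\kappa\,e^{q(\zeta)}\vartheta_\phi(z,\zeta),$$
where $q$ is a quadratic form. Since
$d\widetilde{\gamma z}\equiv\kappa^{-1}\gamma\,d\tilde z$ modulo $\widetilde{\gamma z}$, we
get $\gamma^*\alpha_{\gamma\phi}=\alpha_\phi$. Thus $\alpha_\phi$ is invariant under a
congruence subgroup.

A term of $\alpha_\phi$ with $m\neq0$ is the differential of
$\phi(v)e^{\pi ic\Omega_z(v)}/(\pi icm)$, and the sum of these functions tends to zero as
$\im z_n\to\infty$. So $\alpha_\phi$ is closed, and its periods on $N$ are those of
$\sum_{m=0}2\phi(v)e^{-\pi c|r|^2}r\cdot dw$. This is nonzero when $\phi$ is the
characteristic function of a coset $(0,ir_0,0)+\mathcal L$, with $r_0\neq0$ and
$\mathcal L$ a sufficiently sparse lattice. Hence $\rho(\re\alpha_\phi)\neq0$. \qed

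\medskip
Fix a prime $q_0$ that ramifies in $E$.

\begin{lem}
There is a finite dimensional rational subspace $W\subset\mathcal H$ such that the
restriction map $W\to\Hom(N_\fc,\R)$

(i) is onto if the line $\fc$ is close enough to $Ee_0$ in the $q_0$-adic topology;

(ii) is zero if $\fc$ is close enough to $Ee_n$ in that topology;

(iii) has even rank for every $\fc$.
\label{lW}
\end{lem}

\pf{Lemma \ref{lW}} Put $\mathcal H_0=\Hom(\Gamma(M_0),\R)$. Every $\gamma\in G^1(\Q)$ can
be written as $\gamma=pg$ in $G^1(\A_f)$, with $p\in P(\A_f)$ and with the prime-to-$q_0$
part of $g$ in a fixed compact set. Choose a power $s>1$ of $q_0$ such that the
prime-to-$q_0$ part of $d(s)$ fixes $g\mathcal H_0$ pointwise for all such $g$. Let $d$ be
the component of $d(s)$ at $q_0$, and put
$$W=\{s\alpha-d\alpha:\alpha\in\mathcal H_0\}.$$

If $\gamma^{-1}e_0$ spans a line close to $Ee_0$, we may take $g_{q_0}$ so close to $1$
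that it fixes $\mathcal H_0$ and $d\mathcal H_0$. Then $gd\alpha=d(s)g\alpha$. Since $d(s)$
commutes with $p$ modulo $N(\A_f)$, we get $\rho(\gamma d\alpha)=s^{-1}\rho(\gamma\alpha)$.
With Lemma \ref{ltheta} this proves (i). If the line is close to $Ee_n$, we take $g_{q_0}$
close to $\iota$ and get $\rho(\gamma d\alpha)=s\rho(\gamma\alpha)$. This proves (ii).

A homomorphism to $\R$ kills the centers of the cusp groups. So every class in $\mathcal H$
is the real part of a unique holomorphic one-form on a smooth toroidal compactification.
This makes $\mathcal H$ a complex vector space on which $G^1(\A_f)$ acts complex linearly,
and $W$ is a complex subspace. Restriction to $\fc$ is restriction to a boundary abelian
variety, so it is complex linear. This proves (iii). \qed

\medskip
Choose $M_1\geq3$ divisible by $2$, by the discriminant of $E$ and by all $a_l$, and such
that $\Gamma(M_1)$ fixes $W$. Then $W\subset\Hom(\Gamma(M_1),\R)$.

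\subsection{The congruence character and its open cusps}

From now on $M$, $b$, $j$ and $R=M^k$ are as in Theorem \ref{t2}, $\Gamma=\Gamma(R)$,
$\chi=\chi_R^{\,j}$, and $S$ is the set of primes dividing $M$. At a prime $q\in S$, the
symbol $O(R^m)$ denotes a quantity of norm at most $C|R|_q^m$, with $C$ independent of $k$
and $j$.

Let $K=\prod K_q\subset G(\A_f)$ be the principal congruence subgroup of level $R$. For
$q\in S$ we have $K_q=\exp(R\fg_q)$, where $\fg_q$ is the lattice of integral matrices in
$\fg(\Q_q)$. Let $\psi$ be the standard character of $\A/\Q$, and put
\begin{equation}
\tau(\exp Y)=\psi_q\bigl(jR^{-2}\tr(\Xi Y)\bigr),\qquad Y\in R\fg_q.
\label{tau}
\end{equation}
This defines a character $\tau$ of $K$, trivial outside $S$, with $\tau=\chi^{-1}$ on
$\Gamma$. It is trivial on $K\cap N$ and on $K\cap N^-$. Fix a base point $o$ in the ball
of $H$. A function $u$ with character $\chi$ lifts to $G(\Q)\backslash G(\A)$ by
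$$\varphi(\gamma g_\infty\kappa)=\tau(\kappa)u(g_\infty o),\qquad
\gamma\in G(\Q),\ \kappa\in K,$$
and we set $\varphi=0$ outside $G(\Q)G(\R)K$.

\begin{lem}
Let $q=q_0$ and $g\in G(\Q_q)$. If $\tau$ is trivial on $K_q\cap g^{-1}Ng$, then either
$g\in Px$ with $x\in N^-$, or $g\in P\iota x$ with $x\in N$. In both cases $x=1+O(R)$.
\label{lopen}
\end{lem}

\pf{Lemma \ref{lopen}} We may assume that $g$ lies in a fixed compact set. By (\ref{tau}),
$\tr(g\Xi g^{-1}Y)=O(R)$ for $Y$ in a fixed lattice of $\fn$. The annihilator of $\fn$ is
the Lie algebra of $P$, so $v=g^{-1}e_0$ satisfies $\Xi v=\mu v+O(R)$ for a scalar $\mu$.
The entries of $\Xi$ are distinct elements of the field $E_q$. Hence $v$ is within $O(R)$
of a multiple of some $e_l$. As $v$ is isotropic and $k$ is large, $l=0$ or $l=n$. \qed

\medskip
Thus the open cusps form two sets: $\cB$, those that are $q_0$-adically close to $Ee_0$,
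and $\cA$, those close to $Ee_n$. The lines $Ee_0$ and $Ee_n$ are open, so neither set is
empty. By Lemma \ref{lW}, $W$ restricts to zero at the cusps in $\cA$, and restricts onto
at the cusps in $\cB$.

\begin{lem}
There is $\lambda<0$ with the following property. Let $\Delta_0f=\lambda f$, and let $f$ be
square integrable apart from its constant terms. If the constant terms at $\cA$ vanish,
then $f=0$.
\label{lscat}
\end{lem}

\pf{Lemma \ref{lscat}} For $\nu>n$, the Eisenstein series $E_\fc$ of an open cusp has the
constant term $\delta_{\fc'\fc}y^{n+\nu}+\Phi_{\fc'\fc}(\nu)y^{n-\nu}$ at $\fc'$. We claim
that $\Phi_{\fb'\fb}=0$ for $\fb,\fb'\in\cB$.

On $G^1(\A)$ the constant term of $E_\fb$ is $F+F^*$, where
$F^*(g)=\int_{N(\A)}F(\iota xg)dx$. Both functions are left invariant under $N(\A)$ and
transform by $\tau$ on the right. Let $a=d(\exp R)\in K_{q_0}$. Then $\tau(a)^2\neq1$ by
(\ref{tau}). Since $\Xi$ is orthogonal to $\fn$ and $\fn^-$, we have
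$\tau(x^{-1}ax)=\tau(a)$ for the elements $x$ of Lemma \ref{lopen}. So left translation by
$a$ multiplies any such function by $\tau(a)$ at points of the first kind in that lemma,
and by $\tau(a)^{-1}$ at points of the second kind. The function $F$ is supported on points
of the first kind. As $\iota a=a^{-1}\iota$, it follows that $F^*(ag)=\tau(a)^{-1}F^*(g)$
for all $g$. So $F^*$ vanishes at points of the first kind, which is the claim.

Since $\Phi(\nu)\Phi(-\nu)=1$, we can choose $\nu>n$ with $\Phi(\nu)$ invertible. Put
$\lambda=n^2-\nu^2$. There are no square integrable solutions with $\lambda<0$, so
$f=\sum c_\fc E_\fc$. The hypothesis says that the vectors $c$ and $\Phi c$ vanish on
$\cA$. By the claim, $\Phi c$ vanishes on $\cB$ as well. Hence $c=0$. \qed

\subsection{Closing the cusps}

Call $\theta\in W$ {\it regular} if $\chi e^{i\theta}$ is nontrivial on $\Gamma_\fc$ for
every $\fc\notin\cA$. By Lemma \ref{lW}, the other points form a locally finite union of
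affine subspaces of codimension at least two. So almost every ray $\{t\beta:t>0\}$ consists
of regular points; we call such a ray regular. A {\it cusp form} at a regular $\theta$ is an
$L^2$ eigenfunction of $\Delta_\theta$ whose constant terms at $\cA$ vanish. Every
eigenfunction with $\lambda\geq n^2$ is a cusp form. By (\ref{conf}) and Rellich's lemma,
the cusp forms of norm one, with $\lambda$ bounded and $\theta$ in a compact set of regular
points, form a compact subset of $L^2$.

The following argument is standard; compare \cite[\S3]{HJ}.

\begin{lem}
On a regular ray there are at most countably many real analytic families
$(u_t,\lambda(t))$, $t>0$, of cusp forms of norm one with the following property. For $t$
outside a countable set, every cusp form at $t\beta$ is a linear combination of those $u_t$
that have the same eigenvalue.
\label{lbranch}
\end{lem}

\pf{Lemma \ref{lbranch}} Following Lax and Phillips \cite{LP}, restrict $Q_{t\beta}$ to the
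functions whose constant terms at $\cA$ vanish for $y\geq2$. By (\ref{conf}) this gives a
self-adjoint analytic family of type (B) with compact resolvent. It has an analytic
orthonormal eigenbasis \cite[Ch.\ VII]{Ka}. The cusp forms are the eigenfunctions whose
constant terms at $\cA$ also vanish on $[1,2]$. Collect the branches that have the same
eigenvalue function. Each collection is finite, and different collections share an
eigenvalue for only countably many $t$. Within a collection, diagonalize analytically the
Gram matrix of these constant terms in $L^2[1,2]$. Each of its eigenvalues either vanishes
identically or has isolated zeros. The eigenvectors of the first kind are the required
families. \qed

\medskip
Put $\mathcal E=\{n^2-\nu^2:\nu\in\Q,\ \nu\neq0\}$. The next lemma is the main analytic
step. To continue eigenfunctions across the opening of a cusp we leave their constant
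terms free, a device also used by Bruggeman \cite{Br}.

\begin{lem}
Let $(u_t,\lambda(t))$ be an analytic family of cusp forms of norm one on a regular ray.
Suppose that $\lambda(t)$ is not a constant belonging to $\mathcal E$. Then the constant
terms of $u_t$ at $\cB$ vanish for all $t$. Along a sequence $t\to0$, the functions $u_t$
converge in $L^2$ to a cusp form of $\Delta_0$, that is, an eigenfunction with no constant
terms.
\label{lclose}
\end{lem}

\pf{Lemma \ref{lclose}} STEP 1. {\it The eigenvalue has a limit at $t=0$.} We have
$\lambda'(t)=2\re\int\langle i\beta u_t,du_t+it\beta u_t\rangle$. The constant terms at
$\cB$ contribute integrals of $2t|\beta|^2|u_{t,\fb}|^2\geq0$. For small $t$ the rest is at
most $C(1+\lambda)$ in absolute value, by (\ref{conf}). So $e^{Ct}(1+\lambda(t))$ is
nondecreasing near $0$, and $\lambda(t)$ has a finite limit $\lambda_0$.

STEP 2. {\it The eigenvalue has a Puiseux expansion.} Let $\mathcal D_0$ be the space of
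$H^1$ functions whose constant terms at $\cA\cup\cB$ vanish for $y\geq2$. Let $\mathcal D$
be obtained from the $H^1$ functions with no constant terms at $\cA$ by discarding the part
$y>2$ of the constant terms at $\cB$. For small complex $t$ define
$$\mathcal L(t,\lambda):\mathcal D\to\mathcal D_0^*,\qquad
f\mapsto Q_{t\beta}(f,\cdot)-\lambda(f,\cdot),$$
where the form is extended polynomially in $t$. By (\ref{conf}) these operators are
bounded, and the same formula gives Fredholm operators $\mathcal D_0\to\mathcal D_0^*$. A
subspace of finite codimension in $\mathcal D$ is a closed subspace of $\mathcal D_0$. So
$\mathcal L(t,\lambda)$ has closed range and finite dimensional kernel. Invert it on the
left on a complement of the kernel at a given point. This identifies the nearby kernels
with those of a holomorphic family of maps defined on a finite dimensional space. Hence the
set of $(t,\lambda)$ where the kernel is nonzero is complex analytic.

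The constant terms of an element of the kernel solve (\ref{ode}), and so extend to all $y$.
By Lemma \ref{lscat} the analytic set is proper. It contains $(t,\lambda(t))$ for small
$t>0$. By Puiseux's theorem there is $m\geq1$ such that, with $t=x^m$, both $\lambda$ and
$\nu=\sqrt{n^2-\lambda}$ are holomorphic in $x$ near $0$. We can also choose holomorphic
$f_1(x),\dots,f_r(x)\in\mathcal D$ that form a basis of the kernel for small $x\neq0$.

STEP 3. {\it The constant terms vanish.} For $\fb\in\cB$ put $\kappa=|\beta_\fb|>0$. If
$\nu\not\equiv0$, let
$$g_0=y^nt^\nu I_{-\nu}(t\kappa y),\qquad g_1=-y^nt^{-\nu}I_\nu(t\kappa y),\qquad
\omega(x)=t^{2\nu}.$$
If $\nu\equiv0$, let
$$g_0=y^n\bigl(K_0(t\kappa y)+I_0(t\kappa y)\log t\bigr),\qquad g_1=-y^nI_0(t\kappa y),
\qquad\omega(x)=\log t.$$
In both cases $g_0$ and $g_1$ are holomorphic in $x$ at $0$. For small $x>0$ they solve
(\ref{ode}), their Wronskian is nonzero and independent of $\kappa$, and
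$g_0+\omega(x)g_1$ is the square integrable solution. Since $\nu$ is not a nonzero rational
constant, $\omega$ has infinitely many branches around $x=0$. It is therefore
transcendental over the field of meromorphic germs at $0$.

Let $C(x)$ be the matrix of the Cauchy data at $y=2$ of the constant terms at $\cB$ of
$f_1,\dots,f_r$. Let $B(x,\eta)$ be the matrix of the Wronskians of these constant terms
with $g_0+\eta g_1$. It is holomorphic in $x$ and affine in $\eta$, and
$\ker C(x)\subset\ker B(x,\eta)$.

We claim that the kernels are equal for $\eta=2i$ and small $x>0$. As $t$ and $\lambda$ are
real, Green's formula shows that a combination with positive weights of the fluxes
$\im(f_\fb'\bar f_\fb)(2)$, $\fb\in\cB$, vanishes for every $f\in\ker\mathcal L$. If $\nu$
is real, then $g_0$ and $g_1$ are real, and the flux of $g_0+2ig_1$ is
$2(g_0g_1'-g_0'g_1)$. If $\nu$ is imaginary and nonzero, then $g_1=-\bar g_0$, and the flux
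is $\frac{3i}{2}(g_0g_1'-g_0'g_1)$. In either case it is nonzero and the same for all
$\fb$. So if every $f_\fb$ is a multiple of $g_0+2ig_1$, then every $f_\fb$ is zero. This
proves the claim.

It follows that some minor of $B$, of size equal to the generic rank of $C$, is a nonzero
polynomial in $\eta$ over the meromorphic germs. By transcendence it does not vanish
identically on $\eta=\omega(x)$. Hence $\ker B(x,\omega(x))=\ker C(x)$ for small $x>0$
outside a countable set. The function $u_t$ is square integrable, so it lies in the first
kernel. Its constant terms at $\cB$ therefore vanish for these $t$, and by analyticity for
all $t$.

STEP 4. The functions $u_t$ now stay bounded in $\mathcal D_0$ as $t\to0$, and
$\mathcal D_0$ embeds compactly in $L^2$. A limit has norm one, has no constant terms, and
satisfies $\Delta_0u=\lambda_0u$. \qed

\begin{cor}
Suppose that $\Delta_\theta$ has an embedded eigenvalue for a set of $\theta\in W$ of
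positive measure. Then there are a cusp form $u\neq0$ of $\Delta_0$ and an integer $D\geq1$
such that
\begin{equation}
u_{\fb,\xi}=0\quad\mbox{for all }\fb\in\cB,\ \xi\in D\Lambda_\fb.
\label{van}
\end{equation}
\label{cor}
\end{cor}

\pf{Corollary \ref{cor}} Let $\Lambda=W\cap\Hom(\Gamma,2\pi\Z)$, a lattice in $W$. By Lemma
\ref{lW}(i) there is $D$ such that the restriction of $\Lambda$ to each $\fb\in\cB$
contains $D\Lambda_\fb$. For $v\in\Lambda$, multiplication by $e^{i\int v}$ carries
$\Delta_{v+\theta}$ to $\Delta_\theta$. Up to a constant factor, it turns the coefficient
$u_{\fb,v_\fb}$ into the constant term at $\fb$.

Let $\Theta_v$ be the set of regular $\theta$ at which some cusp form with eigenvalue
outside $\mathcal E$ has $u_{\fb,v_\fb}\neq0$ for some $\fb\in\cB$. It is measurable, being
the projection of a Borel set of triples $(\theta,\lambda,u)$. By Lemmas \ref{lbranch} and
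\ref{lclose} it meets every regular ray issuing from $v$ in a countable set. So
$\Theta=\bigcup_v\Theta_v$ has measure zero.

By Fubini's theorem there is a regular ray from $0$ that meets $\Theta$ in a null set and
has an embedded eigenvalue at uncountably many points. Lemma \ref{lbranch} gives an
analytic family on this ray with $\lambda(t)\geq n^2$ for some $t$. Then
$\lambda(t)\notin\mathcal E$ for all but countably many $t$. So $u_t$ satisfies
(\ref{van}) for almost all $t$, hence for all $t$. Take the limit given by Lemma
\ref{lclose}. \qed

\subsection{Cusp forms without abelian coefficients}

We show that (\ref{van}) implies $u=0$. The first two lemmas are local. They adapt the
principal series types of Howe \cite{Ho} and Bushnell--Kutzko \cite{BK}.

Let $q\in S$. Let $N_q^\sharp$ and $N_q^\flat$ be the stabilizers of $\tau|_{K_q}$ in
$N(\Z_q)$ and $N^-(\Z_q)$. Since ${\rm ad}\,\Xi$ is invertible on $\fn$ and $\fn^-$, the map
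$x\mapsto\Ad(x)\Xi-\Xi$ gives isomorphisms of varieties $N\to\fn$ and $N^-\to\fn^-$. By
(\ref{tau}), both stabilizers therefore consist of elements $1+O(R)$. Put
$$J_q=N_q^\sharp K_q=N_q^\sharp\,(K_q\cap L)(K_q\cap N^-),$$
and extend $\tau$ to $J_q$ trivially on $N_q^\sharp$. Choose $d_q=d(q^c)$, with $c\geq1$
independent of $k$, so that $d_qN_q^\sharp d_q^{-1}\subset K_q$. For a smooth
representation $\pi$, let $\pi^\tau$ be the subspace on which $J_q$ acts by $\tau$. Let
$e^\sharp$ be the average over $N_q^\sharp$, and put $U_q=e^\sharp\pi(d_q)$.

The same definitions can be made for $H$. The orthogonal projection of $\fg$ to the Lie
algebra of $H$ preserves $\fg_q$. So the stabilizer of $\tau|_{K_q\cap H}$ in $N_H(\Z_q)$
is $N_q^\sharp\cap H$, and the resulting group $J_q^H$ is contained in $J_q$.

\begin{lem}
Let $\pi$ be a smooth representation of $G(\Q_q)$ or of $H(\Q_q)$.

(i) If $K_q$ acts on $v\neq0$ by $\tau$, then $e^\sharp\pi(x)v\neq0$ for some
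$x\in N_q^\flat$.

(ii) The operator $U_q$ maps $\pi^\tau$ injectively to itself.
\label{lU}
\end{lem}

\pf{Lemma \ref{lU}} (i) The group $N_q^\sharp$ acts on such vectors through
$N_q^\sharp/(N\cap K_q)$. The logarithm embeds this quotient in $\fn/(\fn\cap R\fg_q)$. Let
$v'\neq0$ be the component of $v$ for one of its characters. The inverse of that character
has the form $\exp Y\mapsto\psi_q(jR^{-2}\tr(Y'Y))$ with $Y'\in\fn^-$, where the right side
equals $1$ for all $Y\in R\fg_q$. Define $x\in N^-$ by $\Xi-\Ad(x)^{-1}\Xi=Y'$. Then
$x\in N_q^\flat$. For $g=\exp Y\in N_q^\sharp$ we have
$$\log(gxg^{-1}x^{-1})=Y-\Ad(x)Y+O(R^3).$$
So the commutator lies in $K_q$, and $\tau$ takes on it the value
$\psi_q(jR^{-2}\tr(Y'Y))$. Hence $e^\sharp\pi(x)v=\pi(x)v'\neq0$.

(ii) Let $v\in\pi^\tau$. The vector $\pi(d_q)v$ is fixed by $K_q\cap N^-$, and $K_q\cap L$
acts on it by $\tau$. By the factorization of $J_q$, the vector $U_qv$ is its projection to
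$\pi^\tau$. If $U_qv=0$, the average of $\pi(g)v$ over $g\in d_q^{-1}N_q^\sharp d_q$ is
zero. This group contains $N_q^\sharp$ and lies in $N(\Z_q)$. For $g\notin N_q^\sharp$, the
group $K_q$ acts on $\pi(g)v$ by a character different from $\tau$. Projecting the average
to the character $\tau$ of $K_q$ gives $v=0$. \qed

\begin{lem}
Let $\pi$ be an irreducible smooth representation of $H(\Q_q)$ with $\pi^\tau\neq0$. Then
$\pi$ is an irreducible principal series and $\dim\pi^\tau=1$. In any Whittaker model of
$\pi$, a nonzero vector of $\pi^\tau$ does not vanish identically on $T(\Q_q)$.
\label{lPS}
\end{lem}

\pf{Lemma \ref{lPS}} The operator $\pi(d_q)^{-m}U_q^m$ is the average over
$d_q^{-m}(N_q^\sharp\cap H)d_q^m$, and these groups exhaust $N_H(\Q_q)$. By Lemma
\ref{lU}(ii), $\pi^\tau$ injects into the Jacquet module. So $\pi$ is a constituent of some
$I(\mu)$ with $\mu=\tau$ on $T\cap K_q$. For large $k$, (\ref{tau}) and (F1) show that
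$I(\mu)$ is irreducible. Its Jacquet module is made up of the Weyl conjugates of $\mu$.
These are distinct on $T\cap K_q$, so $\dim\pi^\tau=1$.

Realize $\pi$ as $I(\mu^\iota)$. There $\pi^\tau$ is spanned by the function $f$ supported
on $B\iota J_q^H$ with $f(\iota)=1$. On $N_H$, the function $x\mapsto f(\iota x)$ is the
characteristic function of $N_q^\sharp\cap H$. For a generic character $\eta$, the Jacquet
integral $\int f(\iota xd_q^m)\bar\eta(x)dx$ is thus a nonzero multiple of the integral of
$\bar\eta$ over $d_q^m(N_q^\sharp\cap H)d_q^{-m}$. This is nonzero for large $m$. \qed

\begin{lem}
Let $F\in L^2(H(\Q)\backslash H(\A))$ be continuous. Suppose that $F$ transforms by $\tau$
under $J_q^H$ for $q\in S$, and is invariant under the stabilizer of $o$ in $H(\R)$ and
under $H(\Z_\ell)$ for all inert $\ell\notin S$. If $F_Z$ vanishes on
$$\Sigma=\prod_{q\in S}B(\Q_q)J_q^H\times H(\A^S),$$
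then $F=0$.
\label{lH}
\end{lem}

\pf{Lemma \ref{lH}} We first show that almost every constituent $\pi$ in the spectral
decomposition of $F$ is globally generic. For Eisenstein series this follows from the
formula for their Whittaker coefficients, as a product of Jacquet integrals divided by
partial $L$-functions \cite{CS}.

Let $\pi$ be discrete. By Lemma \ref{lPS}, $\pi_q$ is an irreducible principal series for
$q\in S$. Taking $q=q_0$ in (F2), we see that the packet of $\pi$ is tempered. At an inert
prime $\ell\notin S$ the representation $\pi_\ell$ is unramified. Its exponent is less than
$1/2$ in absolute value, by the Jacquet--Shalika bound \cite{JS} for the base change. So it
is an irreducible principal series by (F1). The same holds for $\pi_\infty$, which is a
nontrivial spherical unitary representation of $PU(2,1)$. All remaining places split. By
(F2) the packet consists of $\pi$ alone, and by (F3) $\pi$ is globally generic.

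Consider the subspace of $L^2(H(\Q)\backslash H(\A))$ on which $\prod_{q\in S}J_q^H$ acts
by $\tau$. It is multiplicity free as a representation of $H(\A^S)$. Indeed
$\dim\pi_q^\tau=1$, and the components outside $S$ determine $\pi$. For discrete $\pi$ this
follows from (F2). For Eisenstein series they determine the inducing character up to the
Weyl group. Consequently the spectral projections preserve every closed $H(\A^S)$-invariant
subspace.

Apply this to the orthogonal complement of the Poincar\'e series for a generic character of
$N_H$, with data compactly supported in $N_H(\A)\backslash\Sigma$. It contains $F$, because
Whittaker coefficients are integrals of $F_Z$. Hence the Whittaker coefficient of almost
every component $F_\pi$ vanishes on $\Sigma$. If $F_\pi\neq0$, then
$F_\pi=\bigotimes_{q\in S}v_q\otimes v^S$ with $v_q\in\pi_q^\tau$. By genericity and
uniqueness of Whittaker models, its Whittaker coefficient is a product of nonzero Whittaker
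functions of the $v_q$ and of $v^S$. By Lemma \ref{lPS} this product does not vanish
identically on $\Sigma$. So $F=0$. \qed

\begin{lem}
A cusp form $u$ of $\Delta_0$ that satisfies (\ref{van}) is zero.
\label{lzero}
\end{lem}

\pf{Lemma \ref{lzero}} Suppose that $u\neq0$, and let $\varphi_0$ be its adelic lift. By
Lemma \ref{lU}(i) there is $x\in\prod_{q\in S}N_q^\flat$ such that the average $\varphi$ of
$\varphi_1=\varphi_0(\,\cdot\,x)$ over $\prod_{q\in S}N_q^\sharp$ is nonzero. The groups
$J_q$ act on $\varphi$ by $\tau$.

We first restate (\ref{van}). Let $g\in G(\R)P(\A_f)$, and suppose that
$g_fx=\gamma^{-1}\kappa$ with $\gamma\in G(\Q)$ and $\kappa\in K$. The cusp
$\fb=\gamma Ee_0$ is open, because $x$ fixes $\tau$, and it belongs to $\cB$. The closure
of $\gamma^{-1}\Gamma_\fb\gamma$ in $N(\A_f)$ is $g_f(N\cap K)g_f^{-1}$. Averaging over the
dilation of this group by $D^{-1}$ retains just the abelian coefficients with
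$\xi\in D\Lambda_\fb$. Therefore
\begin{equation}
\int_{d(D)^{-1}(N\cap K)d(D)}(\varphi_1)_Z(gh)\,dh=0,\qquad g\in G(\R)P(\A_f).
\label{avan}
\end{equation}
If $g_fx\notin G(\Q)K$, the integrand is zero and (\ref{avan}) holds trivially.

For a prime $\ell\notin S$ dividing $D$, let $J_\ell\subset K_\ell$ be the inverse image of
$P({\bf F}_\ell)$. Let $U_\ell$ be translation by $d(\ell)\in G(\Q_\ell)$ followed by the
average over $N(\Z_\ell)$. It preserves the $J_\ell$-fixed vectors. It is injective on
them, because there it agrees with an invertible element of the Iwahori--Hecke algebra.

Let $\mathcal V$ be the space of adelic cusp forms that are invariant under the stabilizer
of $o$, have the Laplace eigenvalue of $u$, transform by $\tau$ under the $J_q$, $q\in S$,
and are fixed by these $J_\ell$ and by $K_\ell$ at all other primes. It is finite
dimensional and contains $\varphi$. Let $\mathcal V_0$ be the subspace where
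$\varphi_Z=0$ on $G(\R)P(\A_f)$. Each $U_q$ and $U_\ell$ is injective on $\mathcal V$ and
preserves $\mathcal V_0$, being an average of translations by $P(\A_f)$. So it is bijective
on $\mathcal V_0$. By (\ref{avan}), a product of high powers of these operators sends
$\varphi$ into $\mathcal V_0$. Hence $\varphi\in\mathcal V_0$. Since $\varphi$ is fixed by
$K_\ell$ and $G(\Q_\ell)=P(\Q_\ell)K_\ell$ for every $\ell\notin S$, we obtain
$$\varphi_Z=0\quad\mbox{on }\prod_{q\in S}P(\Q_q)J_q\times G(\A^S).$$

Finally we restrict translates of $\varphi$ to $H$, in the manner of Burger and Sarnak
\cite{BS}. Choose a split prime $p\notin S$. For $g\in G^1(\Q_p)$ the bounded function
$F(h)=\varphi(hg)$ satisfies the hypotheses of Lemma \ref{lH}. So $\varphi(g)=0$. By strong
approximation $G^1(\Q)G^1(\Q_p)$ is dense in $G^1(\A)$, and $\varphi$ vanishes on
$G^1(\A)$. But $\varphi$ is supported on $G(\Q)G(\R)G^1(\A_f)K$, so it is determined by its
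values on $G^1(\A)$. This is a contradiction. \qed

\subsection{Conclusion of the proofs}

\pf{Theorem \ref{t2}} The set $\cA$ is not empty, and its cusps are open for every
$\chi e^{i\theta}$, $\theta\in W$. So the continuous spectrum is $[n^2,\infty)$. The regular
$\theta$ with an embedded eigenvalue form a countable union of compact sets. By Corollary
\ref{cor} and Lemma \ref{lzero} this union has measure zero. \qed

\pf{Theorem \ref{t1}} Take $M$ divisible by $M_1$ and by the level of $\Gamma_0$, and take
$j=1$. Then $\Gamma(R)$ embeds in $\Gamma_0$ with finite index. Induce to $\Gamma_0$ a
character given by Theorem \ref{t2}. Induction does not change the automorphic Laplacian,
up to unitary equivalence. \qed

\pf{Theorem \ref{t3}} Take $M=M_1$, and let $\Lambda_1=W\cap\Hom(\Gamma(M),2\pi\Z)$. For
$R=M^k$ and $m\geq1$, let $\Gamma'\subset\Gamma(R)$ be the common kernel of $\chi_R$ and of
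the characters $e^{i\theta}$, $\theta\in m^{-1}\Lambda_1$. The characters of
$\Gamma(R)/\Gamma'$ are the products $\chi_R^{\,j}e^{i\theta}$. Let $\epsilon$ be the
proportion of them that have an eigenvalue in $[n^2,T]$.

We can make $\epsilon$ as small as we like. The values of $j$ excluded in Theorem \ref{t2}
have proportion at most $\sum_{q\mid M}q^{-b}$. For any other $j$, the $\theta$ with an
eigenvalue in $[n^2,T]$, together with the irregular $\theta$, form a closed null subset of
$W/\Lambda_1$. The $m$-torsion points equidistribute in this torus. So it suffices to take
first $b$, then $k$, and then $m$ large.

It remains to bound the number of eigenvalues. Let $X_0=\Gamma(M)\backslash{\bf CH}^n$, and
let $d$ and $d'$ be the indices of $\Gamma(R)$ and $\Gamma'$ in $\Gamma(M)$. Cut $X_0$ into
a compact part and its cusps, lift this decomposition, and use Neumann bracketing. For one
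character the compact part contributes at most $Cd$ eigenvalues up to $T$, where $C$
depends only on $X_0$ and $T$. In the cusps the tangential energy is at least $y^2$ times
the energy on the cross section $y=1$. Embedded eigenfunctions have no constant terms. So
the cusps contribute at most
$$C\sum_{0<\mu\leq T}\bigl(1+\log(T/\mu)\bigr),$$
where $\mu$ runs over the eigenvalues of the twisted Laplacians of the cross sections. This
sum has at most $Cd$ terms.

Taken over all characters, the $\mu$ are the eigenvalues of the cross sections of
$\Gamma'\backslash{\bf CH}^n$. For small $\eta$, at most $C\eta^{1/2}d'$ of them lie in
$(0,\eta]$. To see this, lift a triangulation of the cross sections of $X_0$. A union of at
most $r$ cells, connected through faces, has first nonzero Neumann eigenvalue at least
$c/r^2$. A component with more than $r$ cells can be cut into such unions, each with
between $c'r$ and $r$ cells. Now take $r$ to be a small multiple of $\eta^{-1/2}$.

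Treating the terms with $\mu\leq\eta$ separately, we get
$$\mathcal N(\Gamma',T)/d'\leq C\eta^{1/3}+C\epsilon\bigl(1+\log(T/\eta)\bigr).$$
This is arbitrarily small if first $\eta$ and then $\epsilon$ are small. We may therefore
choose $\Gamma_i=\Gamma'$, with parameters $k_i\geq i$ and $m_i$, so that
$\mathcal N(\Gamma_i,n^2+i)\leq\vol(\Gamma_i\backslash{\bf CH}^n)/i$. If we also require
$k_{i+1}\geq2k_i$ and $m_i\mid m_{i+1}$, then $\Gamma_{i+1}\subset\Gamma_i$. \qed

\end{document}
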